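\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On a UMD Space Which Is Not $\theta$-Hilbertian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We construct a UMD space with $n$-dimensional subspaces at distance
  at least $c\sqrt n\,(\log n)^{-3/2}$ from Euclidean space. It is not
  isomorphic to a subspace of a quotient of any complex interpolation
  space between a Banach space and a Hilbert space. This answers
  questions of Rubio de Francia and of Pisier in the negative. It also
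  shows that the theorem of Milman and Wolfson has no power type form.
  For spaces of type $p<2$ we determine the critical exponent of the
  logarithmic gain.
\end{abstract}

\section{Introduction}

Many inequalities for vector-valued functions are first proved in
Hilbert space, by orthogonality, and then carried to other spaces by
interpolation. Call a Banach space \emph{$\theta$-Hilbertian} if it is
a complex interpolation space $[X_0,X_1]_\theta$, where $0<\theta<1$
and $X_1$ is a Hilbert space. Pisier \cite{Pi79} showed that
superreflexive lattices are of this form up to isomorphism. He asked
whether every superreflexive space is at least isomorphic to a
subspace of a quotient of such a space, see also \cite{Pi10}. Rubio de
Francia \cite{RdF} proved that for a UMD lattice of functions one can
take $X_0$ to be UMD, and he asked whether all UMD spaces arise in
this way. Some important results have since been proved under this
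hypothesis, among them the vector-valued Carleson theorem of
Hyt\"onen and Lacey \cite{HL}.

There is a closely related problem in finite dimensions. Let $d$
denote the Banach--Mazur distance and put
\[ d_n(X)=\sup\{d(E,\ell_2^{\dim E}) : E\subseteq X,\ \dim E\le n\}.
\]
John's theorem gives $d_n(X)\le\sqrt n$. By the theorem of Milman and
Wolfson \cite{MW}, $d_n(X)=o(\sqrt n)$ holds if and only if $X$ has
type $p$ for some $p>1$. It is an old question whether one then has
$d_n(X)=O(n^\gamma)$ for some $\gamma<1/2$, see \cite{Pi78,TJ,LS}.
This is true if $X$ has type $p$ and cotype $q$ with $1/p-1/q<1/2$,
since $d_n(X)=O(n^{1/p-1/q})$, see \cite{TJ}. A third question
concerns orthonormal systems. Bourgain \cite{Bo} proved that spaces of
nontrivial type satisfy a Hausdorff--Young inequality for systems of
characters. In \cite[Section 8.3]{GKKT} it is asked whether this
extends to all uniformly bounded orthonormal systems, see also the
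introduction of \cite{DV}.

As far as we know, these questions have remained open. We show that a
single example gives a negative answer to all of them. For every
$1<p<2$ we construct a UMD space $X$ of type $p$, an orthonormal
system $(a_k)$ of $\pm1$-valued functions, and vectors $x_k$ in the
unit ball of $X$ such that
\[ \Big\|\sum_{k=0}^{n-1}a_kx_k\Big\|_{L_2(X)}\ge
   \frac{c\,n}{(\log n)^{3/2}},
   \qquad\text{and hence}\qquad
   d_n(X)\ge\frac{c\sqrt n}{(\log n)^{3/2}},
\]
for all $n\ge4$. We also find the critical exponent of the logarithm.
Let $1/p+1/p'=1$. The estimate $d_n(X)=O(\sqrt n(\log n)^{-\alpha})$
holds for all spaces of type $p$ if and only if $\alpha\le1/p'$.

Our lower bound resembles a device of Hinrichs and Wenzel \cite{HW}. To
separate the trigonometric system from rearranged Walsh systems, they
use the values of one system as coefficients for the other. The
resulting \emph{key function} has the peak of a Dirichlet kernel when
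the two systems agree, and a counting argument for an even moment
shows that it is much flatter in the cases they treat. We construct
a norm which measures the peaks that a coefficient sequence
produces in a fixed system. We impose
a condition on submatrices, saying that a
short sum has few peaks. The main point of the paper is that this
condition allows us to make the norm UMD.

The paper is arranged as follows. Section 2 contains a renorming lemma
in the spirit of the three space arguments of Enflo, Lindenstrauss and
Pisier \cite{ELP}. In Section 3 we attach key functions to a sign
matrix and derive lower bounds from them. The matrix is chosen in
Section 4. In Section 5 we construct the norms by real interpolation.
Section 6 answers the three questions and treats the exponent of the
logarithm.

All spaces are complex. We write $[n]=\{0,\dots,n-1\}$, and $e_k$
denotes a unit vector of the standard basis. Background on UMD spaces
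and on interpolation can be found in \cite{HNVW} and \cite{BL}.

\section{Renorming}

Let $T:L_2(\mu)\to L_2(\nu)$ be a linear operator, where $\mu$ and
$\nu$ are measures on finite sets. For a Banach space $X$, let
$\|T\|_X$ be the norm of
$T\otimes\mathrm{Id}_X:L_2(\mu;X)\to L_2(\nu;X)$. We need two kinds
of such operators.

An orthonormal system $\A_n=(a_0,\dots,a_{n-1})$ of simple functions
on a probability space is identified with the operator
$\xi\mapsto\sum\xi_ka_k$ on $\ell_2^n$. So $\|\A_n\|_X$ is the best
constant in
\[ \Big\|\sum_{k\in[n]}a_kx_k\Big\|_{L_2(X)}\le
   C\Big(\sum_{k\in[n]}\|x_k\|^2\Big)^{1/2}.
\]
The system of the first $n$ Rademacher functions $r_k$ is denoted by
$\Rad_n$. The type $p$ constant $T_p(X)$ is the best constant in
$\|\sum r_kx_k\|_{L_2(X)}\le C(\sum\|x_k\|^p)^{1/p}$ for all finite
sums.

The UMD constant $\beta(X)$ is the supremum of $\|T\|_X$ over all
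operators which multiply the differences of a finite dyadic martingale
by fixed signs. The space $X$ is UMD if and only if $\beta(X)<\infty$,
and UMD spaces are superreflexive. We use the estimates
\begin{equation}\label{eq:umd}
  \beta(\ell_s)<\infty\quad(1<s<\infty),\qquad
  \beta(\ell_1^m),\ \beta(\ell_\infty^m)\le C\log m\quad(m\ge2).
\end{equation}
For all this see \cite[Sections 4.2 and 4.3]{HNVW}.

The quantity $\|T\|_X$ does not increase when we pass to a subspace or
a quotient, and it equals $\|T\|$ for a nonzero Hilbert space. The
following relations are also standard:
\begin{align}
  \|T\|_X&\le d(X,Y)\,\|T\|_Y,\label{eq:iso}\\
  \|T\|_{(\sum X_j)_{\ell_2}}&=\sup_j\|T\|_{X_j},\label{eq:sum}\\
  \|T\|_{[X_0,X_1]_\theta}&\le
     \|T\|_{X_0}^{1-\theta}\|T\|_{X_1}^\theta,\label{eq:complex}\\
  \|T\|_{(X_0,X_1)_{\theta,2}}&\le
     \sqrt2\,\max(\|T\|_{X_0},\|T\|_{X_1}).\label{eq:real}
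\end{align}
Here $(X_0,X_1)_{\theta,2}$ is the real interpolation space with norm
\[ \Big(\int_0^\infty t^{-2\theta}K(t,x)^2\,\frac{dt}t\Big)^{1/2},
   \qquad
   K(t,x)=\inf_{x=x_0+x_1}\big(\|x_0\|_{X_0}+t\|x_1\|_{X_1}\big).
\]
To see \eqref{eq:real}, note that each $K(t,\cdot)$ is
$\sqrt2$-equivalent to a quotient norm of an $\ell_2$-sum of $X_0$ and
a rescaled copy of $X_1$, and integrate over $t$. Applying
\eqref{eq:iso} to the span of $n$ vectors, we get
\begin{equation}\label{eq:dn}
  \|\A_n\|_X\le d_n(X)\le\sqrt n.
\end{equation}

Now let $Z$ be a finite-dimensional normed space, $Y$ a subspace, and
$Q:Z\to Z/Y$ the quotient map. By an example of Kalton \cite{Ka},
$\beta(Z)$ cannot be bounded in terms of $\beta(Y)$ and $\beta(Z/Y)$.
However, such a bound does hold after a change of norm which costs a
factor of order $\beta(Z)$. For $0<\eps\le1$, let $Z_\eps$ be the
space $Z$ with the norm
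\[ \|z\|_\eps=\big(\eps^2\|z\|^2+\|Qz\|^2\big)^{1/2}.
\]
Then
\begin{equation}\label{eq:equiv}
  \eps\|z\|\le\|z\|_\eps\le\sqrt2\,\|z\|,\qquad
  T_p(Z_\eps)\le\sqrt2\,T_p(Z).
\end{equation}
The second assertion follows by using the type inequality in $Z$ and
in $Z/Y$.

\begin{lemma}\label{renorm}
  For every operator $T$ as above,
  \[ \|T\|_{Z_\eps}\le2\|T\|_Y+\|T\|_{Z/Y}+\eps\|T\|_Z. \]
\end{lemma}
\begin{proof}
  Let $f$ have norm $1$ in $L_2(Z_\eps)$, so that
  $\eps\|f\|_{L_2(Z)}\le1$ and $\|Qf\|_{L_2(Z/Y)}\le1$. Choosing a
  lifting of least norm at each point, we find $g$ with $Qg=Qf$ and
  $\|g\|_{L_2(Z)}\le1$. Since $f-g$ takes its values in $Y$,
  \[ \eps\|Tf\|_{L_2(Z)}
     \le\eps\|T\|_Y\|f-g\|_{L_2(Z)}+\eps\|T\|_Z\|g\|_{L_2(Z)}
     \le2\|T\|_Y+\eps\|T\|_Z.
  \]
  Moreover, $QTf=TQf$ has norm at most $\|T\|_{Z/Y}$. Add the two
  estimates.
\end{proof}

For type, a small loss in the exponent makes the change of norm
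unnecessary. This goes back to \cite{ELP}. We derive the form we need
from Lemma \ref{renorm}.

\begin{lemma}\label{type}
  Let $1<p<s\le2$. If $\|\Rad_N\|_Y$ and $\|\Rad_N\|_{Z/Y}$ are at
  most $bN^{1/s-1/2}$ for all $N$, then $T_p(Z)$ is bounded in terms
  of $p$, $s$ and $b$.
\end{lemma}
\begin{proof}
  Fix $u\in(p,s)$ and then $N\ge2$ with
  $3bN^{1/s-1/2}+1\le N^{1/u-1/2}$. Put $\eps=N^{-1/2}$. Lemma
  \ref{renorm} and \eqref{eq:dn} give
  $\|\Rad_N\|_{Z_\eps}\le N^{1/u-1/2}$. The numbers
  $\|\Rad_M\|_{Z_\eps}$ increase with $M$. They are submultiplicative,
  as one sees by giving each block of a Rademacher sum an additional
  independent sign. Hence
  $\|\Rad_M\|_{Z_\eps}\le(NM)^{1/u-1/2}$ for all $M$.

  Let $z_1,z_2,\dots$ be a finite sequence with decreasing norms in
  $Z_\eps$ and $\sum\|z_k\|_\eps^p\le1$. Then
  $\|z_k\|_\eps\le k^{-1/p}$. Splitting into the blocks
  $2^j\le k<2^{j+1}$, we obtain
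  \[ \Big\|\sum_kr_kz_k\Big\|_{L_2(Z_\eps)}
     \le N^{1/u-1/2}\sum_{j\ge0}2^{j(1/u-1/p)}<\infty.
  \]
  This bounds $T_p(Z_\eps)$, and $d(Z,Z_\eps)\le\sqrt{2N}$ by
  \eqref{eq:equiv}.
\end{proof}

\section{The key functions}

Let $H=(h_{ik})$ be an $m\times n$ matrix of signs. We regard its
columns as a system of functions on $[m]$. Much as in \cite{HW}, we
compare an orthonormal system $\A_n$ with this system through the
function
\[ F(\omega,i)=\sum_{k\in[n]}a_k(\omega)h_{ik}. \]
We say that a normed space $E=(\C^n,\|\cdot\|_E)$ is
\emph{$\Lambda$-adapted} to $H$ if
\begin{equation}\label{eq:adapted}
  \Lambda^{-1}\|H\xi\|_\infty\le\|\xi\|_E\le\|\xi\|_1
  \qquad\text{for all }\xi\in\C^n.
\end{equation}
In such a space the vectors $e_k$ have norm at most $1$, and the
choice $\xi_k=a_k(\omega)$ gives
\begin{equation}\label{eq:test}
  \Big\|\sum_{k\in[n]}a_k(\omega)e_k\Big\|_E\ge
  \Lambda^{-1}\max_{i\in[m]}|F(\omega,i)|.
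\end{equation}
So we look for a system whose key function has peaks of the full
height $n$. One exists as soon as the columns of $H$ are almost
orthogonal, in the sense that
\begin{equation}\label{eq:gram}
  \sum_{k<l}|g_{kl}|\le1,\qquad\text{where}\quad
  g_{kl}=\frac1m\sum_{i\in[m]}h_{ik}h_{il}.
\end{equation}

\begin{lemma}\label{peak}
  If $H$ satisfies \eqref{eq:gram}, then there is an orthonormal
  system $\A_n$ of $\pm1$-valued functions with mean zero such that
  $\max_i|F(\omega,i)|=n$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
  We define two probability measures on $\{-1,1\}^n$. Let $\mu_1$ be
  the distribution of a uniformly chosen row of $H$, multiplied by an
  independent random sign. Let $\mu_2$ have the density
  $1-\sum_{k<l}g_{kl}\omega_k\omega_l$ with respect to the uniform
  measure. This density is nonnegative by \eqref{eq:gram}. Both
  measures are invariant under $\omega\mapsto-\omega$. For $k<l$, the
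  integral of $\omega_k\omega_l$ is $g_{kl}$ for $\mu_1$ and $-g_{kl}$
  for $\mu_2$. Hence the functions $a_k(\omega)=\omega_k$ are
  orthonormal and have mean zero for $(\mu_1+\mu_2)/2$. If $\omega$ or
  $-\omega$ is the $i$-th row of $H$, then $|F(\omega,i)|=n$.
\end{proof}

We now put finite systems together.

\begin{proposition}\label{glue}
  For $n\ge2$, let $H_n$ be a sign matrix with $n$ columns satisfying
  \eqref{eq:gram}. Let $E_n$ be $C(\log n)^\alpha$-adapted to $H_n$,
  where $C,\alpha>0$, and let $X=(\sum_{j\ge1}E_{2^j})_{\ell_2}$. Then
  there are a constant $c>0$, an orthonormal system $(a_k)_{k\ge0}$ of
  $\pm1$-valued functions on $[0,1]$, and vectors $x_k$ in the unit
  ball of $X$ such that, for $n\ge4$,
  \[ \Big\|\sum_{k\in[n]}a_kx_k\Big\|_{L_2(X)}\ge
     \frac{c\,n}{(\log n)^\alpha}
     \qquad\text{and}\qquad
     d_n(X)\ge\|\A_n\|_X\ge\frac{c\sqrt n}{(\log n)^\alpha}.
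  \]
\end{proposition}
\begin{proof}
  For $j\ge1$, let the block $(a_k)_{2^j\le k<2^{j+1}}$ have the
  distribution of the system which Lemma \ref{peak} provides for
  $H_{2^j}$. Realize these blocks and two further random signs
  $a_0,a_1$ independently on $[0,1]$. Since all means vanish, the
  resulting system is orthonormal. Put $x_0=x_1=0$, and let
  $(x_k)_{2^j\le k<2^{j+1}}$ be the standard basis of the summand
  $E_{2^j}$.

  Given $n\ge4$, choose $j$ with $2^{j+1}\le n<2^{j+2}$. Project onto
  $E_{2^j}$ and use \eqref{eq:test}. This gives
  \[ \Big\|\sum_{k\in[n]}a_kx_k\Big\|_{L_2(X)}\ge
     \frac{2^j}{\sqrt2\,C(\log2^j)^\alpha}\ge
     \frac n{4\sqrt2\,C(\log n)^\alpha}.
  \]
  The second assertion follows from \eqref{eq:dn}.
\end{proof}

\section{The choice of the matrix}

It remains to find adapted norms with good geometry. For this we need
a matrix all of whose submatrices have small norm. It is well known
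that random signs have this property. We include the argument, which
rests on the classical count of the terms in an even moment.

\begin{lemma}\label{matrix}
  Let $n\ge2$ and $m=n^4$. There are a number $\kappa$ with
  $1\le\kappa\le C\sqrt{\log n}$ and an $m\times n$ sign matrix $H_n$
  satisfying \eqref{eq:gram} with the following property. For every
  $L\ge1$, each submatrix with at most $L$ rows and at most $L$
  columns has Euclidean operator norm at most $\kappa\sqrt L$.
\end{lemma}
\begin{proof}
  Put $\lambda=\lceil\log_2(324mn)\rceil$ and $\kappa=4\sqrt\lambda$.
  Let the $h_{ik}$ be independent random signs. For real numbers
  $c_{ik}$ with $\sum c_{ik}^2=1$, consider $S=\sum c_{ik}h_{ik}$.
  When $S^{2r}$ is expanded, a product of signs has nonzero mean only
  if its factors can be matched in equal pairs. There are at most
  $(2r)^r$ matchings, and the terms belonging to one matching sum to
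  $1$. So $\E S^{2r}\le(2r)^r$. For an integer $L\ge1$ and
  $r=\lambda L$, Markov's inequality gives
  \[ \mathbb P\big(|S|>\kappa\sqrt L/2\big)\le2^{-\lambda L}. \]

  There are at most $(mn)^L$ submatrices with at most $L$ rows and at
  most $L$ columns. The norm of such a submatrix $B$ is the same over
  the real and the complex numbers. It is at most twice the maximum of
  $|\langle Bu,v\rangle|$, where $u$ and $v$ run through $1/4$-nets of
  the real unit spheres. These nets can be chosen with at most $9^L$
  elements each. Hence the assertion about submatrices fails with
  probability at most
  \[ \sum_{L\ge1}\big(81mn\,2^{-\lambda}\big)^L\le\frac13. \]
  Finally, $\E|g_{kl}|\le m^{-1/2}=n^{-2}$ for $k<l$. So
  \eqref{eq:gram} fails with probability at most $1/2$, and some
  choice of signs has both properties.
\end{proof}

We fix these matrices from now on and write $A=H_n/\kappa$. The
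entries of $A$ have modulus at most $1$. The next lemma separates the
peaks of $A\xi$ from the rest. The decomposition into blocks used in
its proof is familiar from compressed sensing, see \cite{CRT}.

\begin{lemma}\label{split}
  For all $\xi\in\C^n$ and $t>0$ there is $u\in\C^m$ such that
  \[ \|u\|_2+t\|u-A\xi\|_\infty\le3\big(\|\xi\|_1+t\|\xi\|_2\big). \]
\end{lemma}
\begin{proof}
  If $t<1$, take $u=0$ and use $\|A\xi\|_\infty\le\|\xi\|_1$. If
  $t\ge1$, put $L=\min(\lfloor t^2\rfloor,m)$. Let $R$ index $L$
  coordinates of $A\xi$ of largest modulus, and let
  $u=\mathbf 1_RA\xi$.

  Order the coordinates of $\xi$ by decreasing modulus and cut them
  into consecutive blocks of length $L$, the last one possibly
  shorter. This gives $\xi=\xi^{(0)}+\xi^{(1)}+\cdots$ with
  $\sqrt L\,\|\xi^{(j)}\|_2\le\|\xi^{(j-1)}\|_1$ for $j\ge1$. By Lemma
  \ref{matrix},
  \[ \|u\|_2\le\sqrt L\sum_j\|\xi^{(j)}\|_2\le t\|\xi\|_2+\|\xi\|_1.
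  \]
  If $L=m$, then $u=A\xi$. Otherwise $L\ge t^2/2$, and the choice of
  $R$ implies
  \[ t\|u-A\xi\|_\infty\le tL^{-1/2}\|u\|_2\le\sqrt2\,\|u\|_2. \]
  Since $1+\sqrt2\le3$, the lemma follows.
\end{proof}

\section{An interpolation space}

Fix $1<p<2$. Choose $\theta\in(0,1)$ such that the exponents defined
by
\[ \frac1{p_0}=1-\frac\theta2,\qquad\frac1{q_0}=\frac{1-\theta}2 \]
satisfy $p<p_0$. For instance, if $p<4/3$ we may take $\theta=1/2$,
$p_0=4/3$ and $q_0=4$. Fix also $s\in(p,p_0)$ and
$v\in(q_0,\infty)$. In this section, constants may depend on these
exponents, but never on $n$.

On $\C^m\times\C^n$ we consider the two norms
\[ \|(y,\xi)\|_{V_0}=\|y\|_2+\|\xi\|_1,\qquad
   \|(y,\xi)\|_{V_1}=\|y-A\xi\|_\infty+\|\xi\|_2,
\]
and we put
\[ Z=(V_0,V_1)_{\theta,2},\qquad Y=\{(y,0):y\in\C^m\}\subseteq Z. \]
We identify $Z/Y$ with $\C^n$ by $Q(y,\xi)=\xi$.

\begin{lemma}\label{crude}
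  We have $\beta(Z)\le C\log n$. With
  $c_\theta=(2\theta(1-\theta))^{-1/2}$, we also have
  \[ c_\theta\|A\xi\|_\infty\le\|(0,\xi)\|_Z\le2c_\theta\|\xi\|_1. \]
\end{lemma}
\begin{proof}
  The space $V_0$ is $\ell_2^m\oplus_1\ell_1^n$. The map
  $(y,\xi)\mapsto(y-A\xi,\xi)$ is an isometry of $V_1$ onto
  $\ell_\infty^m\oplus_1\ell_2^n$. As $m=n^4$, the first claim follows
  from \eqref{eq:umd}, \eqref{eq:iso}, \eqref{eq:sum} and
  \eqref{eq:real}.

  The seminorm $\|y-A\xi\|_\infty$ is dominated by the norms of both
  $V_0$ and $V_1$. Both norms of $(0,\xi)$ are at most $2\|\xi\|_1$.
  Therefore
  \[ \min(1,t)\|A\xi\|_\infty\le K(t,(0,\xi))\le2\min(1,t)\|\xi\|_1,
  \]
  and integration gives the second claim.
\end{proof}

Although the norm of $Z$ depends on $A$, the norms of $Y$ and $Z/Y$
essentially do not. This is where Lemma \ref{split} enters. In the
language of interpolation theory, it says that $Y$ defines a
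$K$-closed subcouple. The next proof is an instance of the general
theory of subcouples and quotient couples, see Pisier \cite{Pi92} and
Janson \cite{Ja}.

\begin{proposition}\label{exact}
  With constants of equivalence independent of $n$,
  \[ Y=(\ell_2^m,\ell_\infty^m)_{\theta,2}\qquad\text{and}\qquad
     Z/Y=(\ell_1^n,\ell_2^n)_{\theta,2}.
  \]
\end{proposition}
\begin{proof}
  For the first identity it is enough to show that
  \[ K(t,(y,0);V_0,V_1)\le K(t,y;\ell_2^m,\ell_\infty^m)
     \le3K(t,(y,0);V_0,V_1).
  \]
  The left inequality follows by using only decompositions inside $Y$.
  An arbitrary decomposition has the form
  $(y,0)=(y_0,-\xi)+(y_1,\xi)$. Choose $u$ for $\xi$ and $t$ as in
  Lemma \ref{split}. Then $y=(y_0+u)+(y_1-u)$ and
  \begin{align*}
    \|y_0+u\|_2+t\|y_1-u\|_\infty
    &\le\|y_0\|_2+t\|y_1-A\xi\|_\infty+3\big(\|\xi\|_1+t\|\xi\|_2\big)\\
    &\le3\big(\|(y_0,-\xi)\|_{V_0}+t\|(y_1,\xi)\|_{V_1}\big).
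  \end{align*}
  This proves the right inequality.

  Write $P=(\ell_1^n,\ell_2^n)_{\theta,2}$. The map $Q$ is a
  contraction from $V_0$ to $\ell_1^n$ and from $V_1$ to $\ell_2^n$.
  So $\|\xi\|_P\le\|\xi\|_{Z/Y}$. For the converse we use the
  equivalence of the $K$- and $J$-methods
  \cite[Sections 3.2 and 3.3]{BL}. It states that, with constants
  depending only on $\theta$, the norm of $x$ in
  $(X_0,X_1)_{\theta,2}$ is equivalent to the infimum of
  \[ \Big(\sum_{j\in\mathbb Z}2^{-2j\theta}
     \big(\|x_j\|_{X_0}+2^j\|x_j\|_{X_1}\big)^2\Big)^{1/2}
  \]
  over all representations $x=\sum x_j$. Whenever this expression is
  finite, $\sum x_j$ converges absolutely in $X_0+X_1$.

  Take a representation $\xi=\sum\xi^{(j)}$ for which the expression
  is at most $C\|\xi\|_P$. Lemma \ref{split} with $t=2^j$ provides
  vectors $z_j=(u_j,\xi^{(j)})$ with
  \[ \|z_j\|_{V_0}+2^j\|z_j\|_{V_1}\le
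     4\big(\|\xi^{(j)}\|_1+2^j\|\xi^{(j)}\|_2\big).
  \]
  Then $z=\sum z_j$ satisfies $Qz=\xi$ and $\|z\|_Z\le C'\|\xi\|_P$.
\end{proof}

\begin{corollary}\label{good}
  The constants $\beta(Y)$, $\beta(Z/Y)$ and $T_p(Z)$ are bounded
  independently of $n$.
\end{corollary}
\begin{proof}
  By \cite[Theorem 5.3.1]{BL}, for $1\le a<b\le\infty$ and $0<\eta<1$
  the space $(\ell_a,\ell_b)_{\eta,2}$ is the Lorentz space
  $\ell_{r,2}$, where $1/r=(1-\eta)/a+\eta/b$. So Proposition
  \ref{exact} shows that $Y$ and $Z/Y$ are uniformly isomorphic to
  subspaces of $\ell_{q_0,2}$ and $\ell_{p_0,2}$, respectively. By the
  same theorem, each of these two spaces is of the form
  $(\ell_s,\ell_v)_{\eta,2}$. Now \eqref{eq:real} gives
  \[ \|T\|_Y,\ \|T\|_{Z/Y}\le C\max(\|T\|_{\ell_s},\|T\|_{\ell_v}) \]
  for all $T$. The UMD constants are thus bounded by \eqref{eq:umd}.
  Since $\ell_s$ and $\ell_v$ have type $s$, the right hand side is
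  $O(N^{1/s-1/2})$ for $T=\Rad_N$. So Lemma \ref{type} applies.
\end{proof}

We can now produce the norms required in Section 3.

\begin{theorem}\label{finite}
  Let $1<p<2$. There is a constant $C$ such that for every $n\ge2$
  there are normed spaces $E_n$ and $G_n$ with the following
  properties.
  \begin{enumerate}
  \item[(i)] $E_n$ is $C(\log n)^{3/2}$-adapted to $H_n$, and
    $\beta(E_n)\le C$, $T_p(E_n)\le C$.
  \item[(ii)] $G_n$ is $C(\log n)^{1/2}$-adapted to $H_n$, and
    $T_p(G_n)\le C$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Put $\|\xi\|_{G_n}=\|(0,\xi)\|_Z/(2c_\theta)$. This norm is
  $2\kappa$-adapted by Lemma \ref{crude}, and (ii) follows from
  Corollary \ref{good}.

  For (i), let $\eps=1/\log_2n$. Lemmas \ref{renorm} and \ref{crude}
  and Corollary \ref{good} give
  \[ \beta(Z_\eps)\le2\beta(Y)+\beta(Z/Y)+\eps\beta(Z)\le C. \]
  Put $\|\xi\|_{E_n}=\|(0,\xi)\|_\eps/(2\sqrt2\,c_\theta)$. Then $E_n$
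  is isometric to a subspace of $Z_\eps$. By \eqref{eq:equiv}, its
  type $p$ constant is bounded and it is
  $(2\sqrt2\,\kappa/\eps)$-adapted.
\end{proof}

\section{Application to the geometry of Banach spaces}

We first obtain the UMD space announced in the introduction and draw
the consequences. After that we turn to general spaces of type $p$.

\subsection{Distance from Euclidean space}

\begin{theorem}\label{main}
  For every $1<p<2$ there are a separable UMD space $X$ of type $p$,
  an orthonormal system $(a_k)_{k\ge0}$ of $\pm1$-valued functions on
  $[0,1]$, vectors $x_k$ in the unit ball of $X$, and a constant $c>0$
  such that, for all $n\ge4$,
  \[ \Big\|\sum_{k\in[n]}a_kx_k\Big\|_{L_2(X)}\ge
     \frac{c\,n}{(\log n)^{3/2}}
     \qquad\text{and}\qquad
     d_n(X)\ge\|\A_n\|_X\ge\frac{c\sqrt n}{(\log n)^{3/2}}.
  \]
  In particular, there is no $\gamma<1/2$ with $d_n(X)=O(n^\gamma)$.
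\end{theorem}
\begin{proof}
  Apply Proposition \ref{glue} to the spaces $E_n$ of Theorem
  \ref{finite}. The space $X$ is UMD by \eqref{eq:sum}. Since $p\le2$,
  Minkowski's inequality gives $T_p(X)\le\sup_nT_p(E_n)<\infty$.
\end{proof}

\subsection{Interpolation with Hilbert spaces}

The space $X$ of Theorem \ref{main} is UMD and hence superreflexive.
So the next result answers both the question of Rubio de Francia and
that of Pisier.

\begin{theorem}
  The space $X$ is not isomorphic to a subspace of a quotient of
  $[X_0,X_1]_\eta$ for any $0<\eta<1$ and any Banach couple in which
  $X_1$ is a Hilbert space. The same holds if $X_1$ is only assumed to
  satisfy $d_n(X_1)=O(n^\gamma)$ for some $\gamma<1/2$.
\end{theorem}
\begin{proof}
  Otherwise \eqref{eq:iso}, \eqref{eq:complex} and \eqref{eq:dn} would
  give
  \[ \|\A_n\|_X\le C\|\A_n\|_{X_0}^{1-\eta}\|\A_n\|_{X_1}^\eta
     \le C'n^{1/2-\eta(1/2-\gamma)},
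  \]
  where $\gamma=0$ for a Hilbert space. This contradicts Theorem
  \ref{main} for large $n$.
\end{proof}

\subsection{Hausdorff--Young inequalities}

\begin{corollary}
  Let $X$ and $(a_k)$ be as in Theorem \ref{main}, and let $1<r\le2$.
  There is no constant $C$ such that
  \[ \Big\|\sum_ka_ky_k\Big\|_{L_{r'}(X)}\le
     C\Big(\sum_k\|y_k\|^r\Big)^{1/r}
  \]
  for all finite sequences $(y_k)$ in $X$. Nor is there a constant $C$
  such that
  \[ \Big(\sum_k\Big\|\int_0^1f(t)a_k(t)\,dt\Big\|^{r'}\Big)^{1/r'}
     \le C\|f\|_{L_r(X^*)}
  \]
  for all $f\in L_r(X^*)$.
\end{corollary}
\begin{proof}
  For the vectors $x_0,\dots,x_{n-1}$, the first inequality would give
  $cn(\log n)^{-3/2}\le Cn^{1/r}$, which is false for large $n$. The
  second inequality implies the first, by pairing $\sum a_ky_k$ with
  $f$ and using H\"older's inequality.
\end{proof}

\begin{remark}
  By Bourgain's theorem \cite{Bo}, $X$ does satisfy such inequalities,
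  for some $r>1$, for the Walsh and trigonometric systems. Accordingly,
  the matrices of these systems could not be used in Section 4. For
  example, the Walsh matrix of order $4^j$ contains a $2^j\times2^j$
  submatrix of ones, indexed by a subgroup and its annihilator.
\end{remark}

\subsection{The exponent of the logarithm}

Finally we show that type $p$ always yields a logarithmic gain over
John's bound, and we determine its size. The covering lemma below
combines two known methods, namely Maurey's empirical method and the
iteration behind the duality of entropy numbers for operators with
values in a Hilbert space, see \cite{TJ87}.

\begin{lemma}\label{cover}
  Let $1<p\le2$, let $E$ be a nonzero finite-dimensional space, and
  put $\tau=T_p(E)$. Let $\mu$ be a finitely supported probability
  measure on the unit ball of $E$. For every $t>0$, the unit ball of
  $E^*$ can be partitioned into at most $\exp(C_p(\tau/t)^{p'})$ sets
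  of diameter at most $t$ in $L_2(\mu)$.
\end{lemma}
\begin{proof}
  Define $U:L_2(\mu)\to E$ by $Uf=\int f(x)\,x\,d\mu(x)$. We first
  cover the image of the unit ball. Add a new point $*$ to the support
  of $\mu$, let it represent the vector $0$, and put
  $\tilde\mu=(\mu+\delta_*)/2$. If $f\ge0$ and $\|f\|_2\le1$, then
  $f\mu+(1-\int f\,d\mu)\delta_*$ is a probability measure with
  barycenter $Uf$. Its density has norm at most $2$ in
  $L_2(\tilde\mu)$.

  Take $N$ independent samples from this measure. By symmetrization,
  the expected distance of their mean from $Uf$ is at most
  $2\tau N^{-1/p'}$. So the set of $N$-tuples whose mean lies within
  $\rho=4\tau N^{-1/p'}$ of $Uf$ has probability at least $1/2$. By
  the Cauchy--Schwarz inequality, this set has
  $\tilde\mu^{\otimes N}$-measure at least $4^{-N-1}$. The sets
  belonging to $f$ and $g$ are disjoint if $\|Uf-Ug\|>2\rho$. Hence
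  all these points $Uf$ are covered by $4^{N+1}$ balls of radius
  $2\rho$.

  A complex function in the unit ball has the form
  $f_1-f_2+if_3-if_4$ with $f_j$ as above. So the image of the whole
  unit ball is covered by $4^{4N+4}$ balls of radius $8\rho$. Given
  $0<\delta\le1$, take $N=\lceil(64\tau/\delta)^{p'}\rceil$. We obtain
  a partition of this image into at most $\exp(C_p(\tau/\delta)^{p'})$
  sets of diameter at most $\delta$.

  Now let $t\le1$, and let $S$ be a subset of the unit ball of $E^*$
  with diameter at most $2t$ in $L_2(\mu)$. Fix $\varphi_0\in S$. For
  $\varphi\in S$, the function
  $f_\varphi=\overline{(\varphi-\varphi_0)}/(2t)$ lies in the unit
  ball of $L_2(\mu)$. Use the above partition with $\delta=t/4$, and
  divide $S$ according to the cell containing $Uf_\varphi$. If
  $\varphi$ and $\psi$ lie in the same part, then
  \[ \|\varphi-\psi\|_{L_2(\mu)}^2
     =2t\,(\varphi-\psi)(Uf_\varphi-Uf_\psi)
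     \le2t\cdot2\cdot\frac t4=t^2.
  \]
  The whole unit ball of $E^*$ has diameter at most $2$. Apply this
  step successively for $t=1,1/2,1/4,\dots$. The bounds for the
  logarithms of the numbers of parts form a geometric series, and the
  lemma follows.
\end{proof}

\begin{theorem}
  Let $1<p<2$.
  \begin{enumerate}
  \item[(i)] Every Banach space $X$ of type $p$ satisfies
    \[ d_n(X)\le C_p\,T_p(X)\,\frac{\sqrt n}{(\log n)^{1/p'}}
       \qquad\text{for }n\ge2.
    \]
  \item[(ii)] For every $\alpha>1/p'$ there are a Banach space $X$ of
    type $p$ and $c>0$ such that
    $d_n(X)\ge c\sqrt n\,(\log n)^{-\alpha}$ for $n\ge4$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  (i) Let $E\subseteq X$ have dimension at most $n$, and put
  $\tau=T_p(X)$. By the factorization criterion of Lindenstrauss and
  Pe{\l}czy\'nski, $d(E,\ell_2^{\dim E})$ is the supremum of $\|T\|_E$
  over all contractions $T$ on the spaces $\ell_2^N$, see
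  \cite[Chapter 2]{Pi86}. Write unit vectors of $\ell_2^N(E)$ and
  $\ell_2^N(E^*)$ as $(\sqrt{\mu_j}\,x_j)$ and
  $(\sqrt{\nu_i}\,\varphi_i)$. Here $\|x_j\|=\|\varphi_i\|=1$, and
  $(\mu_j)$ and $(\nu_i)$ are probability vectors. By trace duality it
  is enough to bound the trace norm of the matrix
  \[ B=\big(\sqrt{\nu_i\mu_j}\,\varphi_i(x_j)\big)_{i,j}. \]

  Apply Lemma \ref{cover} to $\mu=\sum\mu_j\delta_{x_j}$ with
  $t=C_p'\tau(\log n)^{-1/p'}$, where $C_p'$ is so large that there
  are at most $\sqrt n$ parts. Choose a representative in each part.
  Let $B'$ arise from $B$ by replacing each $\varphi_i$ by its
  representative. Then $B'$ has rank at most $\sqrt n$ and
  Hilbert--Schmidt norm at most $1$. The matrix $B-B'$ factors through
  $E$, so it has rank at most $n$, and its Hilbert--Schmidt norm is at
  most $t$. Hence the trace norm of $B$ is at most $n^{1/4}+t\sqrt n$,
  which proves (i).

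  (ii) Choose $r\in(p,2)$ so close to $2$ that $\eta=r'/p'$ satisfies
  $\eta/2\le\alpha$. Let $G_n$ be given by Theorem \ref{finite}(ii)
  for the exponent $r$, and put $W_n=[\ell_1^n,G_n]_\eta$. The
  operator $(x_k)\mapsto\sum r_kx_k$ has norm $1$ from
  $\ell_1^N(\ell_1^n)$ to $L_2(\ell_1^n)$, and norm at most $C$ from
  $\ell_r^N(G_n)$ to $L_2(G_n)$. Since $1/p=1-\eta+\eta/r$,
  interpolation gives $T_p(W_n)\le C^\eta$.

  The space $\ell_1^n$ is $1$-adapted to $H_n$. Interpolating both
  inequalities in \eqref{eq:adapted}, we see that $W_n$ is
  $C^\eta(\log n)^{\eta/2}$-adapted. So the space
  $X=(\sum_{j\ge1}W_{2^j})_{\ell_2}$ has type $p$, and Proposition
  \ref{glue} gives the required lower bound.
\end{proof}

\noindent{\bf Final remarks:} {\bf 1.} The number $1/2$ in the known
sufficient condition $1/p-1/q<1/2$ for a power type bound cannot be
increased, even for UMD spaces. Indeed, $Z^*$ has the subspace
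$(Z/Y)^*$ with quotient $Y^*$. These are uniformly isomorphic to
subspaces of $\ell_{p_0',2}$ and $\ell_{q_0',2}$. As in Corollary
\ref{good}, it follows that $T_{q'}(Z^*)$ is bounded for every finite
$q>q_0$. Hence $Z$, $Z/Y$ and $Z_\eps$ have bounded cotype $q$
constants. Since $1/p_0-1/q_0=1/2$, the space in Theorem \ref{main}
can be given type $p$ and cotype $q$ for any $1<p<2<q<\infty$ with
$1/p-1/q>1/2$.

{\bf 2.} We do not know the best exponent of the logarithm within the
class of UMD spaces. In our exponent $3/2$, the part $1/2$ comes from
Lemma \ref{matrix}, and the rest comes from the bound
$\beta(Z)\le C\log n$. Any improvement of this last bound would
improve Theorem \ref{main} by the same factor.

\end{document}
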